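# Closed ideals of operators on $(\bigoplus\ell_1^n)_{c_0}$ and on the separable classical Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Laustsen, Odell, Schlumprecht and Zsák asked whether the algebra of operators on $(\bigoplus\ell_1^n)_{c_0}$ has only four closed ideals. We show that it has $2^{\mathfrak c}$, the largest possible number. We also determine the number of closed ideals for every space $(\bigoplus\ell_q^n)_{c_0}$ and $(\bigoplus\ell_q^n)_{\ell_1}$, and for every finite direct sum of separable $L_p(\mu)$ and $C(K)$ spaces. In particular, the number is $2^{\mathfrak c}$ for $C[0,\omega^\omega]$, $C[0,1]$ and $\ell_1\oplus c_0$. It is at least $2^{\mathfrak c}$ for $\ell_\infty$.

## 1. Introduction

Let $\nu(Z)$ be the number of closed two-sided ideals in the algebra $\mathcal B(Z)$ of bounded operators on a Banach space $Z$, counting $\{0\}$ and $\mathcal B(Z)$. If $Z$ is separable, then $|\mathcal B(Z)|\le\mathfrak c$, so $\nu(Z)\le 2^{\mathfrak c}$. An ideal is *small* if it consists of strictly singular operators. We write $q'$ for the exponent conjugate to $q$.

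### Previous results

- $\nu(\ell_p)=\nu(c_0)=3$ for $1\le p<\infty$, by Calkin for $p=2$ and by Gohberg, Markus and Feldman [GMF] in general. Also $\nu=4$ for $(\bigoplus\ell_2^n)_{c_0}$ and its dual [LLR, LSZ].
- For $X=(\bigoplus\ell_1^n)_{c_0}$, Laustsen, Odell, Schlumprecht and Zsák [LOSZ] proved that $\mathcal B(X)$ has a unique maximal ideal. They left open whether it equals $\overline{\mathcal G}_{c_0}(X)$, the closure of the operators factoring through $c_0$. Equality is equivalent to $\nu(X)=4$. Leung [Le] proved uniqueness of the maximal ideal for $X^*$.
- Johnson and Schechtman [JS] proved $\nu(L_p)=2^{\mathfrak c}$ for $1<p\ne2<\infty$. Freeman, Schlumprecht and Zsák [FSZ] proved the same for $\ell_p\oplus\ell_q$ with $1\le p<q<\infty$, and for $\ell_p\oplus c_0$ with $1<p<\infty$. For $\ell_1\oplus c_0$, Sirotkin and Wallis [SW] obtained the lower bound $\aleph_1$.
- Johnson, Pisier and Schechtman [JPS] found $\mathfrak c$ small closed ideals for $L_1$, $C[0,1]$ and $\ell_\infty$. Nasseri [N] found a new non-small closed ideal for $L_1$. He also reports that Acuaviva has announced $\nu(L_1)=2^{\mathfrak c}$, by constructions related to complemented subspaces of $L_1$.
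- The algebra $\mathcal B(C[0,\omega^\omega])$ has a unique maximal ideal (Brooker; see [KL]). To my knowledge, only finitely many of its closed ideals were known.

### New results

**Theorem A.** *For $1\le q\le\infty$,*
$$\nu\Big(\big(\textstyle\bigoplus\ell_q^n\big)_{c_0}\Big)=\nu\Big(\big(\textstyle\bigoplus\ell_{q'}^n\big)_{\ell_1}\Big)=\begin{cases}3&q=\infty,\\4&q=2,\\2^{\mathfrak c}&\text{otherwise.}\end{cases}$$
*Moreover, the Problem in the introduction of [LOSZ] has a negative answer. That is, there are uniformly bounded operators $\ell_\infty^m(\ell_1^m)\to L_1$ which neither uniformly factor the identities of the spaces $\ell_1^k$, nor uniformly approximately factor through the spaces $\ell_\infty^k$.*

The first two lines are the known results above. Combined with [LOSZ, Theorem B], the case $q=1$ gives $2^{\mathfrak c}$ closed ideals between $\overline{\mathcal G}_{c_0}(X)$ and the maximal ideal.

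**Theorem B.** *Let $Z$ be an infinite-dimensional finite direct sum of separable spaces of the form $L_p(\mu)$, $1\le p<\infty$, or $C(K)$. Then either $Z$ is isomorphic to $c_0$ or some $\ell_p$, and $\nu(Z)=3$, or else $\nu(Z)=2^{\mathfrak c}$.*

The new cases are $\ell_1\oplus c_0$ and all infinite-dimensional separable $C(K)$ spaces not isomorphic to $c_0$.

**Theorem C.** *If $Z=L_1[0,1]$, or if $Z$ is any Banach space containing an isomorphic copy of $C[0,1]$, then $\mathcal B(Z)$ has at least $2^{\mathfrak c}$ small closed ideals. This applies in particular to $\ell_\infty$.*

In view of Acuaviva's announcement, I claim no priority for the equality $\nu(L_1)=2^{\mathfrak c}$ itself. The point of Theorem C is that the ideals are small and transfer to other spaces. Our proofs do not use the announcement.

The overall scheme is that of [JS]. We construct a sequence of operators, each of which looks trivial at the scales of its predecessors but is far from trivial at its own scale. Each of Sections 3–7 uses a different construction.

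We use real scalars. The complex results follow by complexifying the independent families defined below, since taking real parts shows that they remain independent. Euclidean norms are written $|\cdot|$.

## 2. Independent families

Fix a family $\mathcal C$ of $\mathfrak c$ infinite subsets of $\mathbb N$ with pairwise finite intersections. Call a family $(D_\alpha)_{\alpha\in\mathcal C}$ in $\mathcal B(E,F)$ *independent* if no $D_\alpha$ lies in the closed linear span of
$$\{AD_\beta B:\ \beta\ne\alpha,\ A\in\mathcal B(F),\ B\in\mathcal B(E)\}.$$

**Lemma 1.**

1. *If $(D_\alpha^*)$ is independent, then so is $(D_\alpha)$.*
2. *Suppose that $S_\alpha=UD_\alpha V$ and $D_\alpha=U'S_\alpha V'$ for fixed operators $U,V,U',V'$. If $(D_\alpha)$ is independent, then so is $(S_\alpha)$.*
3. *If $(D_\alpha)$ is independent and $E,F$ are isomorphic to complemented subspaces of $Z$, then $\nu(Z)\ge2^{\mathfrak c}$.*
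4. *Suppose there are seminorms $p_m\le\|\cdot\|$ on $\mathcal B(E,F)$, a number $c>0$ and numbers $\varepsilon_m\to0$ such that, for all contractions $A,B$,*
$$p_m(D_\alpha)\ge c\quad(m\in\alpha),\qquad p_m(AD_\beta B)\le\varepsilon_m\quad(m\notin\beta).$$
*Then $(D_\alpha)$ is independent.*

*Proof.* For (1), take adjoints. For (2), apply the map $S\mapsto U'SV'$.

For (3), part (2) gives an independent family in $\mathcal B(Z)$. Its distinct subfamilies generate distinct closed ideals.

For (4), let $S=\sum_{j\le r}A_jD_{\beta_j}B_j$ with all $\beta_j\neq\alpha$. Letting $m\to\infty$ in the infinite set $\alpha\setminus\bigcup_j\beta_j$ gives $\|D_\alpha-S\|\ge c$. ∎

Given uniformly bounded operators $T_m:E_m\to F_m$, their *diagonal family* consists of the operators $D_\alpha$, between specified direct sums, that act as $T_m$ for $m\in\alpha$ and as $0$ for $m\notin\alpha$.

## 3. The space $(\bigoplus\ell_1^n)_{c_0}$ and its dual

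Let $\pi_2$ denote the 2-summing norm. We use the following forms of the theorems of Grothendieck and Pietsch [DJT].

- If $R:\ell_1\to\ell_2$ or $R:C(K)\to L_1(\mu)$, then $\pi_2(R)\le K_G\|R\|$.
- Every 2-summing operator $R$ factors through a $C(K)$ space as $R=vu$, with $\|u\|\le1$ and $\|v\|\le\pi_2(R)$.

The operator in the next lemma is modelled on the factorization of $\ell_2^n$ through $\ell_\infty(\ell_1)$ with constant $O(\sqrt{\log n})$, which I recall from work around [BCLT]. We do not use that result.

**Lemma 2.** *There are absolute constants $c,C>0$ with the following property. For every integer $r\ge2$, with $n=r^2$, there are a finite set $\Omega$, an operator $T$ from $E=\ell_\infty(\Omega;\ell_1^n)$ to a finite-dimensional $\ell_1$-space $F$, and a random vector $f$ in the unit ball of $E$ such that:*

(a) *$\pi_2(T|_G)\le C$ for every subspace $G\subset E$ with $\dim G\le\log n$;*

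(b) *$T$ factors through a Hilbert space with constant at most $C$;*

(c) *$\|Tf\|\ge c$ always;*

(d) *$\mathbb E\|Rf\|\le\pi_2(R)/\sqrt r$ for every operator $R$ defined on $E$.*

*Proof.* Put $\lambda=\sqrt{n/\log n}$. Split $\{1,\dots,n\}$ into $r$ blocks $I_1,\dots,I_r$ of size $r$, and set
$$\rho(y)=\frac1r\sum_{b=1}^r\max_{j\in I_b}|y_j|\qquad(y\in\mathbb R^n).$$
Let $U$ be Haar distributed on the orthogonal group $O(n)$.

If $P$ is an orthogonal projection of rank at most $\log n$, then $y\mapsto|Py|$ is 1-Lipschitz on the unit sphere and has mean at most $1/\lambda$. Lévy's concentration inequality gives
$$\mathbb P\big(|PU^*e_j|>1/\lambda+t\big)\le2e^{-\kappa nt^2}$$
with $\kappa>0$ absolute. A union bound yields $\mathbb E\max_j|PU^*e_j|\le C_1/\lambda$.

For a unit vector $x$ and a standard Gaussian vector $\gamma\in\mathbb R^n$, we also have
$$\mathbb E\rho(Ux)=\frac{\mathbb E\max_{j\le r}|\gamma_j|}{\mathbb E|\gamma|}\ge\frac{2c}{\lambda}.$$
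Here $C_1$ and $c$ are absolute positive constants.

Both functions of $U$ are 1-Lipschitz for the operator norm. Push Haar measure onto a finite $(c/\lambda)$-net $\Omega\subset O(n)$ by a nearest-point map. The resulting probability $\mu$ satisfies, for all such $P$ and $x$,
$$\sum_{U\in\Omega}\mu(U)\max_j|PU^*e_j|\le\frac{C_1+c}{\lambda},\qquad \sum_{U\in\Omega}\mu(U)\rho(Ux)\ge\frac c\lambda.\tag{1}$$

Define $V:E\to\ell_2^n$ by
$$Vh=\lambda\sum_{U\in\Omega}\mu(U)\,U^*h(U).$$
Choose an embedding $J$ of $\ell_2^n$ into a finite-dimensional $\ell_1$-space $F$ with $|x|\le\|Jx\|\le2|x|$, and put $T=JV$.

Grothendieck's theorem and (1) give
$$\pi_2(PV)\le\lambda\sum_U\mu(U)\,\pi_2(PU^*:\ell_1^n\to\ell_2^n)\le K_G(C_1+c).$$
Taking for $P$ the projection onto $V(G)$ proves (a), with $C=2K_G(C_1+c)$. Taking $P$ of rank one bounds $\|V\|$ and proves (b).

For $y\in\mathbb R^n$, let $j_b$ be the first index in $I_b$ at which $|y_j|$ is largest, and put
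$$\phi(y)=\frac1r\sum_{b=1}^r\operatorname{sign}(y_{j_b})\,e_{j_b}.$$
Then $\|\phi(y)\|_1\le1$ and $\langle\phi(y),y\rangle=\rho(y)$. Let $x$ be uniformly distributed on the unit sphere, and define $f(U)=\phi(Ux)$ for $U\in\Omega$. By (1),
$$\|Tf\|\ge\langle Vf,x\rangle=\lambda\sum_U\mu(U)\rho(Ux)\ge c.$$
This proves (c).

For fixed $U$, the signs of the coordinates of $Ux$ are independent and symmetric, conditionally on their moduli. Hence $\mathbb E\langle f(U),z\rangle^2\le\|z\|_\infty^2/r$ for every $z\in\mathbb R^n$. Since $E^*=\ell_1(\Omega;\ell_\infty^n)$, the triangle inequality in $L_2$ gives
$$(\mathbb E\,\xi(f)^2)^{1/2}\le\|\xi\|/\sqrt r\qquad(\xi\in E^*).$$
As $f$ takes finitely many values, (d) follows from the definition of $\pi_2$. ∎

**Proof of Theorem A for $q=1$.** Apply Lemma 2 inductively with parameters $r_m$, obtaining $T_m:E_m\to F_m$ and $f_m$. Choose $r_m$ so large that
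$$\log r_m^2\ge\dim E_l\quad(l<m),\qquad \sqrt{r_m}\ge m\Gamma_m,$$
where $\Gamma_m=\max\{C,\pi_2(T_1),\dots,\pi_2(T_{m-1})\}$. Then
$$\pi_2(T_lB_l)\le\Gamma_m\quad\text{for all }l\ne m\text{ and all contractions }B_l:E_m\to E_l.\tag{2}$$
For $l<m$ this follows from the definition of $\Gamma_m$, and for $l>m$ from (a).

Let $(D_\alpha)$ be the diagonal family from $E=(\bigoplus E_m)_{c_0}$ to $F=(\bigoplus F_m)_{c_0}$. Its biadjoints form the diagonal family between the $\ell_\infty$-sums. Let $Q_m:F^{**}\to F_m$ be the coordinate projection, and define
$$p_m(S)=\mathbb E\|Q_mSf_m\|\qquad(S\in\mathcal B(E^{**},F^{**})).$$
By (c), $p_m(D_\alpha^{**})\ge c$ for $m\in\alpha$.

Let $m\notin\beta$, and let $A$ and $B$ be contractions on $F^{**}$ and $E^{**}$. Apply (2) and Pietsch's theorem to each coordinate of $D_\beta^{**}B|_{E_m}$. This shows that the whole operator factors, with constant $\Gamma_m$, through an $\ell_\infty$-sum of $C(K)$ spaces. Such a sum is itself a $C(K)$ space, so Grothendieck's theorem gives
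$$\pi_2\big(Q_mAD_\beta^{**}B|_{E_m}\big)\le K_G\Gamma_m.$$
By (d), $p_m(AD_\beta^{**}B)\le K_G/m$.

By Lemma 1, the families $(D_\alpha^{**})$, $(D_\alpha^*)$ and $(D_\alpha)$ are independent. Both $E$ and $F$ are $c_0$-sums of finite-dimensional $\ell_1$-spaces, so they embed complementably in $X$. Hence $\nu(X)=\nu(X^*)=2^{\mathfrak c}$.

It remains to answer the Problem of [LOSZ]. By (b), the $T_m$ do not uniformly factor the identities of $\ell_1^k$. If operators $R_m:E_m\to F_m$ factor uniformly through spaces $\ell_\infty^k$, then $\sup_m\pi_2(R_m)<\infty$. By (c) and (d), $\liminf_m\|T_m-R_m\|\ge c$. Finally, $E_m$ is 1-complemented in $\ell_\infty^k(\ell_1^k)$ for all large $k$, and $F_m$ is 1-complemented in $L_1$. So the $T_m$ give a counterexample of the required form. ∎

## 4. The remaining cases of Theorem A

Fix $2<s<q<\infty$. We treat $q$ and $q'$ together. The use of redundant, almost orthogonal systems of vectors follows [FSZ].

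Given $d$ and $k$, take $d$ orthonormal bases of $\mathbb R^2$ rotated through distinct angles in $[0,\pi/2)$. Their sufficiently high tensor powers are $d$ orthonormal bases of some $\mathbb R^n$. Together these form a system $g_1,\dots,g_N$, with $N=dn$, in which $|\langle g_i,g_j\rangle|\le1/k$ for $i\ne j$.

The Gram matrix of any $k$ or fewer of these vectors has norm at most 2. For a unit vector $x$, separating the $k$ largest coefficients from the others therefore gives
$$\sum_j|\langle x,g_j\rangle|^s\le2+d(2/k)^{(s-2)/2}.$$

Put $d_0=2$. Inductively choose $d_m\ge3m^{q+4}d_{m-1}$, and then $k_m\ge\max_{l<m}N_l$ so large that the last bound is at most 3. This gives systems $(g_{m,j})_{j\le N_m}$ in $\ell_2^{n_m}$ and operators
$$T_m:\ell_2^{n_m}\to\ell_q^{N_m},\qquad T_mx=(\langle x,g_{m,j}\rangle)_j,\qquad \|T_mx\|_s^s\le3|x|^s.$$
In particular, $\|T_mx\|_q\le\|T_mx\|_s\le2|x|$.

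Fix $m$, and write $n,N,g_j$ for $n_m,N_m,g_{m,j}$. If $l\ne m$ and $W$ is a set of at most $N$ indices, then $\sum_{v\in W}\langle x,g_{l,v}\rangle^2\le d_{m-1}|x|^2$. Consequently, for every $B:\ell_2^n\to\ell_2^{n_l}$,
$$\sum_{v\in W}|B^*g_{l,v}|^2\le d_{m-1}\|B\|_{HS}^2,\tag{3}$$
where $\|\cdot\|_{HS}$ is the Hilbert–Schmidt norm.

Consider the diagonal families of $(T_l)$ and of $(T_l^*)$, both acting between $\ell_1$-sums. Use respectively the seminorms
$$\Big|\frac1N\sum_j\langle Sg_j,e_j\rangle\Big|\qquad\text{and}\qquad\Big|\frac1N\sum_j\langle Se_j,g_j\rangle\Big|,$$
with all vectors in the $m$th summands. They take the value 1 on $D_\alpha$ when $m\in\alpha$. To apply Lemma 1(4), we must bound
$$\Phi=\sum_{l\ne m}\frac1N\sum_{j=1}^N|\langle T_lB_lg_j,A_le_j\rangle|.$$
Here $B_l:\ell_2^n\to\ell_2^{n_l}$ and $A_l:\ell_{q'}^N\to\ell_{q'}^{N_l}$ are contractions. The right-hand factor in Lemma 1(4) maps into an $\ell_1$-sum, so the first family falls under Case 1 below and the second under Case 2.

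**Case 1: $\sum_l|B_lx|\le|x|$ for all $x$.** Put
$$b_l=\|B_l\|_{HS}/\sqrt n=\Big(\frac1N\sum_j|B_lg_j|^2\Big)^{1/2}.$$
Since $\|B_l\|_{HS}\le\sqrt{\pi/2}\,\mathbb E|B_l\gamma|$ for a standard Gaussian vector $\gamma$, we have $\sum_lb_l\le2$.

Fix $l$, and write $A_le_j=y_j+z_j$, where $y_j$ keeps the coordinates of modulus greater than $1/m$. Then $\|y_j\|_1\le m$ and $\|z_j\|_{s'}\le m^{q'/s'-1}$. So the $z_j$ contribute at most $2m^{q'/s'-1}b_l$ to the $l$th term of $\Phi$.

When $y_j\ne0$, choose $v(j)\in\operatorname{supp}y_j$ maximizing $|B_l^*g_{l,v}|$. Each $v$ is chosen at most $m^q$ times, because $\|A_l^*e_v\|_q\le1$. By Cauchy–Schwarz and (3), the $y_j$ contribute at most
$$\frac mN\sum_{j:\,y_j\neq0}|B_l^*g_{l,v(j)}|\le m\Big(\frac{m^qd_{m-1}nb_l^2}{N}\Big)^{1/2}\le\frac{b_l}m.$$
Thus $\Phi\le4m^{q'/s'-1}+2/m$.

**Case 2: $\sum_l\|A_ly\|\le\|y\|$ for all $y$.** Let $J_l=\{j:\|T_lB_lg_j\|_\infty>1/m\}$. For each $j$ select a largest coordinate of $T_lB_lg_j$, and let $W$ be the set of selected indices. By (3),
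$$m^{-s}|J_l|\le\sum_{v\in W}\sum_j|\langle g_j,B_l^*g_{l,v}\rangle|^s\le3\sum_{v\in W}|B_l^*g_{l,v}|^2\le3d_{m-1}n.$$
Hence $|J_l|\le N/m$.

Let $\xi\in\{0,\pm1\}^N$ have independent symmetric coordinates, each nonzero with probability $m/N$. For $j\in J_l$, the event $J_l\cap\operatorname{supp}\xi=\{j\}$ has probability at least $m/(eN)$. On this event the conditional expectation of $\|A_l\xi\|$ is at least $\|A_le_j\|$, by symmetry and convexity. Therefore
$$\frac m{eN}\sum_{l\neq m}\sum_{j\in J_l}\|A_le_j\|\le\mathbb E\sum_l\|A_l\xi\|\le\mathbb E\|\xi\|_{q'}\le m^{1/q'}.$$
For $j\notin J_l$, interpolation between $\ell_s$ and $\ell_\infty$ gives $\|T_lB_lg_j\|_q\le2m^{s/q-1}$. Thus $\Phi\le2e\,m^{-1/q}+2m^{s/q-1}$.

In both cases the bound tends to zero, so both families are independent. They are the adjoints of diagonal families between $c_0$-sums, and these are independent by Lemma 1(1). By Khintchine's inequality, the spaces $\ell_2^n$ are uniformly isomorphic to uniformly complemented subspaces of $\ell_q^{2^n}$ and of $\ell_{q'}^{2^n}$. Lemma 1(3) now completes the proof of Theorem A. ∎

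## 5. The space $C[0,\omega^\omega]$

**Proposition 3.** $\nu(C[0,\omega^\omega])=2^{\mathfrak c}$.

*Proof.* Let $K_h=\{t\subset\mathbb N:|t|\le h\}$, with the topology inherited from $\{0,1\}^{\mathbb N}$. This is a countable compact space whose $h$th derived set is $\{\emptyset\}$. Put $n_m=2^{2^m}$ for $m\geq0$, and
$$E=\Big(\bigoplus_{m\ge1}C(K_{n_m})\Big)_{c_0},\qquad F=\Big(\bigoplus_{m\ge1}C(K_{n_m^2})\Big)_{c_0}.$$
In each case, the one-point compactification of the underlying disjoint union has a single point as its $\omega$th derived set. It is therefore homeomorphic to $[0,\omega^\omega]$, and $E\cong F\cong C[0,\omega^\omega]$ [BP].

For $s\in K_{n_m^2}$, let $s^1$ consist of the first $n_m$ elements of $s$, let $s^2$ consist of the next $n_m$, and so on. If $s$ runs out, the remaining blocks are shorter or empty. Each map $s\mapsto s^b$ is continuous, because $s^b\cap[1,k]$ depends only on $s\cap[1,k]$. Define contractions
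$$T_m:C(K_{n_m})\to C(K_{n_m^2}),\qquad T_mf(s)=\frac1{n_m}\sum_{b=1}^{n_m}f(s^b),$$
and let $(D_\alpha)$ be their diagonal family.

Fix $m$, and put $n=n_m$ and $h=n^2$. In the $m$th summand of $E$, let $u_j(t)=1$ if $j\in t$ and $u_j(t)=0$ otherwise. The sequence $(u_j)$ is bounded and pointwise null, hence weakly null. For a free ultrafilter $\mathcal U$ on $\mathbb N$, define the seminorm
$$p_m(S)=\lim_{j_1\to\mathcal U}\cdots\lim_{j_h\to\mathcal U}\Big\|S\Big(\frac1n\sum_{i=1}^hu_{j_i}\Big)\Big\|.$$
If $|s|=h$, the function $\frac1n\sum_{j\in s}u_j$ is $t\mapsto|s\cap t|/n$. It has norm 1, and its image under $T_m$ takes the value 1 at $s$. Thus $p_m\le\|\cdot\|$, and $p_m(D_\alpha)=1$ for $m\in\alpha$.

Now let $m\notin\beta$, let $B$ be a contraction on $E$, and let $\varepsilon>0$. For $k\ge0$, define finite-rank contractions $R_k$ on $E$ by
$$(R_ky)_l(t)=\begin{cases}y_l(t\cap[1,k])&l\le k,\\0&l>k.\end{cases}$$
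They converge strongly to the identity. Since $(Bu_j)$ is weakly null, we can alternately choose $j_1<\dots<j_h$ and $0=k_0<k_1<\dots<k_h$ so that the vectors $z_i=(R_{k_i}-R_{k_{i-1}})Bu_{j_i}$ satisfy $\|z_i-Bu_{j_i}\|<\varepsilon/h$. Each $j_i$ may be taken in any prescribed member of $\mathcal U$ depending on the earlier choices. So we can also ensure that
$$p_m(D_\beta B)\le\frac1n\Big\|D_\beta\sum_iz_i\Big\|+2\varepsilon.$$

Put $I_i=(k_{i-1},k_i]$. We have $\|z_i\|\le2$, and $(z_i)_l(t)=0$ unless $l\in I_i$ or $t\cap I_i\ne\emptyset$. Hence, for $l\in\beta$ and $s\in K_{n_l^2}$,
$$\Big|T_l\Big(\sum_i(z_i)_l\Big)(s)\Big|\le2+\frac2{n_l}\,\#\{(i,b):s^b\cap I_i\ne\emptyset\}.$$
If $l<m$, the number of pairs is at most $|s|\le n_l^2$. If $l>m$, note that the pairs form a chain in the product order, since both $(I_i)$ and $(s^b)$ are successive sets. Their number is therefore at most $h+n_l\le2n_l$.

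In both cases the right-hand side is at most $2+2n_{m-1}$. So for every contraction $A$,
$$p_m(AD_\beta B)\le p_m(D_\beta B)\le\frac{2+2n_{m-1}}{n_m}\longrightarrow0.$$
Lemma 1 applies. ∎

## 6. The space $\ell_1\oplus c_0$

We use the following theorem of Lubotzky, Phillips and Sarnak [LPS]. For every prime $p\equiv1\pmod4$, with $d=p+1$, there are finite connected $d$-regular graphs of arbitrarily large girth whose adjacency eigenvalues other than $d$ have modulus at most $2\sqrt{d-1}$.

**Proposition 4.** $\nu(\ell_1\oplus c_0)=2^{\mathfrak c}$.

*Proof.* Put $d_0=1$. Inductively choose such graphs $G_m$, with degree $d_m$ and $n_m$ vertices, so that $\sqrt{d_m}\ge m(1+d_{m-1})$. Require also that the girth of $G_m$ exceed 3 and exceed $2n_l$ for all $l<m$. As $G_m$ has no triangles, $n_m\ge2d_m$.

Let $T_m:\ell_1^{n_m}\to\ell_\infty^{n_m}$ be the adjacency matrix of $G_m$. Let $D_\alpha:\ell_1\to c_0$ be the diagonal family, with coordinates indexed by the vertices of all the graphs.

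Fix $m$, and write $n=n_m$ and $d=d_m$. For vertices $u,v$ of $G_m$, set
$$Q_{uv}=\frac{(T_m)_{uv}}{nd}-\frac1{n^2},\qquad p_m(S)=\frac12\Big|\sum_{u,v}Q_{uv}\langle Se_v,e_u\rangle\Big|.$$
Then $\sum|Q_{uv}|\le2$ and $\|Q\|_{\ell_2\to\ell_2}\le2/(n\sqrt d)$. In particular $p_m\le\|\cdot\|$. For $m\in\alpha$ we have $p_m(D_\alpha)=\frac12(1-d/n)\ge\frac14$.

Let $m\notin\beta$, and let $A,B$ be contractions. Then
$$2p_m(AD_\beta B)=\Big|\sum_{u,v}Q_{uv}\langle D_\beta x_v,y_u\rangle\Big|,$$
where $x_v=Be_v$ and $y_u=A^*e_u$ lie in the unit ball of $\ell_1$. This expression is convex and continuous in each of these $2n$ vectors. It therefore suffices to bound it when they are all signed unit basis vectors.

In that case at most $2n$ vertices are involved. Let $H$ be the graph on these vertices whose adjacency matrix is the restriction of $D_\beta$. Each component of $H$ either has maximum degree at most $d_{m-1}$ or, by the girth condition, is a tree. So $H$ can be oriented with all out-degrees at most $d_{m-1}$.

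Let $o_w$ be the indicator vector of the out-neighbours of $w$. The adjacency entry of $H$ at $(w,w')$ equals
$$\langle o_w\oplus e_w,\ e_{w'}\oplus o_{w'}\rangle.$$
Hence $\langle D_\beta x_v,y_u\rangle=\langle a_u,b_v\rangle$ for Hilbert space vectors with $|a_u|^2,|b_v|^2\le1+d_{m-1}$. Consequently
$$p_m(AD_\beta B)\le\tfrac12\|Q\|_{\ell_2\to\ell_2}\,n(1+d_{m-1})\le\frac1m.$$
Lemma 1 applies. ∎

## 7. Proof of Theorem C

We use the standard polynomial construction of $k$-wise independent signs. Inductively put $k_m=2+\sum_{l<m}n_l$, and choose a power of two $n_m$ so large that
$$k_m\le\sqrt{n_m},\qquad n_m^{-1/4}\sqrt{2\log(2n_m^{k_m})}\le1/m.$$
Let $\Omega_m$ be the set of polynomials of degree less than $k_m$ over the field $\mathbb F_{n_m}$, with the uniform probability. Thus $|\Omega_m|=n_m^{k_m}$.

Fix a nontrivial additive character $\chi$ of this field, and put $w_{m,i}(\omega)=\chi(\omega(i))$ for $i\in\mathbb F_{n_m}$. By polynomial interpolation, any $k_m$ of these functions are independent symmetric signs.

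Regard all the $w_{m,i}$ as functions on $\Omega=\prod_m\Omega_m$. They form an orthonormal system, and $L_1(\Omega)$ is isometric to $L_1[0,1]$. Define
$$D_\alpha:\ell_1\to L_1(\Omega),\qquad D_\alpha e_{m,i}=\begin{cases}w_{m,i}&m\in\alpha,\\0&m\notin\alpha.\end{cases}$$

**Lemma 5.** *The family $(D_\alpha)$ is independent.*

*Proof.* The truncation and the kernel estimate below adapt arguments of [JPS].

Let $S=\sum_{j=1}^rA_jD_{\beta_j}B_j$ with all $\beta_j\ne\alpha$. By repeating terms, we may assume that all $A_j,B_j$ are contractions. Take $m\in\alpha\setminus\bigcup_j\beta_j$ and put $n=n_m$. Let $\mathbb E_m$ be the conditional expectation onto $L_1(\Omega_m)$.

Since $\Omega_m$ is finite, there are kernels $a_j$ on $\Omega_m\times\Omega$ such that
$$\mathbb E_mA_jf(s)=\int a_j(s,t)f(t)\,dt,\qquad\int|a_j(s,t)|\,ds\le1\quad\text{for almost every }t.$$
By Markov's inequality, the set
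$$G=\Big\{s\in\Omega_m:\sum_j\int|a_j(s,t)|\,dt\le2r\Big\}$$
has measure at least $1/2$. The functional
$$\Psi(R)=\frac1n\sum_i\int_Gw_{m,i}\,\mathbb E_mRe_{m,i}\,ds$$
has norm at most 1, and $\Psi(D_\alpha)\ge1/2$.

Consider one term $AD_\beta B$ of $S$, with kernel $a$. Each $D_\beta Be_{m,i}$ lies in the closed absolutely convex hull of $W=\{w_{l,i'}:l\in\beta,\ i'\in\mathbb F_{n_l}\}$. So $n|\Psi(AD_\beta B)|$ is at most the supremum, over all choices of $v_i\in W$ and signs $\theta_i$, of
$$\Big|\sum_{v\in W}\int_Gg_v\,\mathbb E_mAv\,ds\Big|,\qquad\text{where }g_v=\sum_{i:\,v_i=v}\theta_iw_{m,i}.\tag{4}$$
Let $c_v=\#\{i:v_i=v\}$. Then $\sum_vc_v=n$, $\|g_v\|_2=\sqrt{c_v}$ and $\|g_v\|_\infty\le c_v$. We discard all $v$ with $c_v=0$.

Call $v$ *exceptional* if $c_v>\sqrt n$, or if $v$ comes from a block $l<m$. There are at most $2\sqrt n$ exceptional $v$. Since $|\mathbb E_mAv|\le2r$ on $G$, their contribution to (4) is at most
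$$2r\sum_{v\text{ exceptional}}\sqrt{c_v}\le2r\,(2\sqrt n\cdot n)^{1/2}\le3rn^{3/4}.$$

The remaining $v$ come from blocks $l>m$, and there are at most $n\le k_l$ of them. They are therefore independent symmetric signs. Summing over these $v$, we have $\sum_vg_v(s)^2\le n^{3/2}$ for every $s$. By the kernel bound and the maximal inequality for subgaussian variables, their contribution is at most
$$\int\max_{s\in\Omega_m}\Big|\sum_vg_v(s)v(t)\Big|\,dt\le n^{3/4}\sqrt{2\log(2|\Omega_m|)}\le\frac nm.$$

Thus $|\Psi(S)|\le r(3rn_m^{-1/4}+1/m)$. Letting $m\to\infty$ gives $\|D_\alpha-S\|\ge1/2$. ∎

Each $D_\alpha$ factors through $L_2(\Omega)$, so it is weakly compact. It is strictly singular because $\ell_1$ has no infinite-dimensional reflexive subspace. Since $\ell_1$ is complemented in $L_1$, the proof of Lemma 1(3) gives $2^{\mathfrak c}$ small closed ideals in $\mathcal B(L_1)$.

Now let $Y\subset Z$ be isomorphic to $C[0,1]$. As $Y^{**}$ is injective, the canonical map $Y\to Y^{**}$ extends to an operator $u:Z\to Y^{**}$. Then $u^*|_{Y^*}$ is a right inverse of the restriction map $Z^*\to Y^*$. Since $L_1$ embeds complementably in $Y^*$, there are operators
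$$J:L_1(\Omega)\to Z^*,\qquad P:Z^*\to L_1(\Omega),\qquad PJ=I.$$
Let $\iota:c_0\to Z$ be an embedding. The surjection $\iota^*:Z^*\to\ell_1$ has a right inverse $\tau$.

The system $(w_{m,i})$ is weakly null in $L_1(\Omega)$. Hence
$$V_\alpha z=\big(\langle z,JD_\alpha e_{m,i}\rangle\big)_{m,i}$$
defines an operator $V_\alpha:Z\to c_0$, with $V_\alpha^*=JD_\alpha$. It is weakly compact with values in $c_0$, so it is strictly singular.

Put $S_\alpha=\iota V_\alpha\in\mathcal B(Z)$. Then
$$S_\alpha^*=JD_\alpha\iota^*,\qquad D_\alpha=PS_\alpha^*\tau.$$
By parts (2) and (1) of Lemma 1, $(S_\alpha)$ is independent. Its subfamilies generate $2^{\mathfrak c}$ small closed ideals. ∎

## 8. Proof of Theorem B

If $Y$ is the range of a projection $P$ on $Z$, then $\nu(Z)\ge\nu(Y)$. Indeed, a closed ideal $\mathcal J$ of $P\mathcal B(Z)P$ generates a closed ideal $\widetilde{\mathcal J}$ of $\mathcal B(Z)$ with $P\widetilde{\mathcal J}P=\mathcal J$.

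An infinite-dimensional separable $L_p(\mu)$ is isomorphic to $\ell_p$ or $L_p[0,1]$. By the theorems of Bessaga–Pełczyński and Milutin [BP, AK], an infinite-dimensional separable $C(K)$ either is isomorphic to $c_0$ or contains a complemented copy of $C[0,\omega^\omega]$.

Suppose that $Z$ is as in Theorem B and is not isomorphic to $c_0$ or any $\ell_p$. Then it contains a complemented copy of one of the following spaces, each of which has $\nu=2^{\mathfrak c}$:

- $L_p[0,1]$ with $1<p\ne2<\infty$, by [JS];
- $\ell_p\oplus\ell_q$ with $1\le p<q<\infty$, or $\ell_p\oplus c_0$ with $1<p<\infty$, by [FSZ];
- $C[0,\omega^\omega]$, by Proposition 3;
- $\ell_1\oplus c_0$, by Proposition 4;
- $L_1[0,1]$, by Theorem C.

Hence $\nu(Z)=2^{\mathfrak c}$. ∎

## References

[AK] F. Albiac, N. J. Kalton, *Topics in Banach Space Theory*, Springer, 2006.

[BCLT] J. Bourgain, P. G. Casazza, J. Lindenstrauss, L. Tzafriri, *Banach spaces with a unique unconditional basis, up to permutation*, Mem. Amer. Math. Soc. no. 322 (1985).

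[BP] C. Bessaga, A. Pełczyński, *Spaces of continuous functions IV*, Studia Math. 19 (1960).

[DJT] J. Diestel, H. Jarchow, A. Tonge, *Absolutely Summing Operators*, Cambridge University Press, 1995.

[FSZ] D. Freeman, Th. Schlumprecht, A. Zsák, *Banach spaces for which the space of operators has $2^{\mathfrak c}$ closed ideals*, arXiv:2006.15415.

[GMF] I. Gohberg, A. Markus, I. Feldman, *Normally solvable operators and ideals associated with them*, Amer. Math. Soc. Transl. 61 (1967).

[JPS] W. B. Johnson, G. Pisier, G. Schechtman, *Ideals in $L(L_1)$*, arXiv:1811.06571.

[JS] W. B. Johnson, G. Schechtman, *The number of closed ideals in $L(L_p)$*, Acta Math. 227 (2021).

[KL] T. Kania, N. J. Laustsen, *Uniqueness of the maximal ideal of the Banach algebra of bounded operators on $C([0,\omega_1])$*, arXiv:1112.4800.

[Le] D. H. Leung, *Ideals of operators on $(\oplus\ell^\infty(n))_{\ell^1}$*, arXiv:1310.7352.

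[LLR] N. J. Laustsen, R. J. Loy, C. J. Read, *The lattice of closed ideals in the Banach algebra of operators on certain Banach spaces*, J. Funct. Anal. 214 (2004).

[LOSZ] N. J. Laustsen, E. Odell, Th. Schlumprecht, A. Zsák, *Dichotomy theorems for random matrices and closed ideals of operators on $(\bigoplus_{n=1}^\infty\ell_1^n)_{c_0}$*, J. London Math. Soc. 86 (2012).

[LPS] A. Lubotzky, R. Phillips, P. Sarnak, *Ramanujan graphs*, Combinatorica 8 (1988).

[LSZ] N. J. Laustsen, Th. Schlumprecht, A. Zsák, *The lattice of closed ideals in the Banach algebra of operators on a certain dual Banach space*, J. Operator Theory 56 (2006).

[N] A. B. Nasseri, *Large ideals in $\mathcal B(L^1(0,1))$*, arXiv:2609.18348.

[SW] G. Sirotkin, B. Wallis, *Sequence-singular operators*, J. Math. Anal. Appl. 443 (2016).
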